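# Modularity of mod $p$ representations of function fields of characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogues at $\ell=p$ of Serre's modularity conjecture and of de Jong's finiteness conjecture. They hold for every curve over a finite field whose characteristic is large compared with the genus, the rank and the ramification. More generally, we show that in large characteristic every stable mod $p$ $F$-gauge on a projective curve lifts to an $F$-isocrystal. The main step is an inequality between the height of a connection and the height of its graded Higgs bundle.

**Contents.** 1. Introduction. 2. Notation. 3. $F$-gauges. 4. Main theorems. 5. Applications.

## 1. Introduction

### 1.1. Main results

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, where $q=p^m$, and let $U\subseteq X$ be the complement of $s$ geometric points. By Abe's theorem [Abe18], irreducible overconvergent $F$-isocrystals on $U$ correspond to cuspidal automorphic representations. Tsuzuki [Tsu23] and D'Addezio [DAd23] showed that such an object is determined by its piece of minimal slope, which up to twist is a $p$-adic Galois representation. We address the corresponding existence problem: which objects modulo $p$ come from $F$-isocrystals, and hence from cusp forms?

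A representation of $\pi_1(U)$ has *inertia of exponent $e$* if the $e$-th power of every inertia element acts trivially. A *twist* is a twist by a character of the Galois group of $\mathbb F_q$.

**Theorem 1.1.1** (Theorem 5.2.1). *For all $g,s,e,n$ there is a constant $p_0$ such that the following holds when $p>p_0$. Every irreducible continuous representation*
$$\bar\rho:\pi_1(U)\to \mathrm{GL}_n(\overline{\mathbb F}_p)$$
*with inertia of exponent $e$ lifts to $\mathrm{GL}_n(\overline{\mathbb Z}_p)$ with inertia of exponent $e$. The lift is attached to a cuspidal automorphic representation unramified on $U$. Up to twist, there are only finitely many such $\bar\rho$.*

The constant does not depend on $m$ or on the curve, and there is no large image hypothesis. For $g\geq 2$ and $U=X$, these representations are abundant: as the constant field grows, the associated vector bundles become dense in their moduli space [DM10]. We deduce Theorem 1.1.1 from the next result.

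**Theorem 1.1.2** (Theorem 5.1.1). *Let $p>p_0(g,s,e,n)$ and let $\mathbb F$ be a finite field of characteristic $p$. Every continuous representation $\pi_1(U)\to\mathrm{GL}_n(\mathbb F((z)))$ with inertia of exponent $e$ has finite image on the geometric fundamental group.*

For coefficients of characteristic $\ell\neq p$, and without the condition on inertia, this is de Jong's conjecture [dJ01]. It was proved by de Jong for $n\leq 2$, by Böckle–Khare under a large image hypothesis [BK06], and by Gaitsgory for odd $\ell$ [Gai07]. See [Luo26] for recent finiteness results in that setting. The passage from finiteness to lifting by counting relations is due to de Jong.

De Jong asked whether the statement persists at $\ell=p$ for projective curves. Laszlo found a counterexample with $p=g=n=2$ [Las01]. The level towers of proper modular curves of $\mathcal D$-elliptic sheaves [LRS93] give counterexamples for every $p$. So a hypothesis on $p$ is needed, and it must involve the genus. We know of no earlier positive result at $\ell=p$ that covers all curves of a given genus $g\geq2$ in a given rank $n\geq 2$.

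### 1.2. $F$-gauges

Galois representations account only for isoclinic $F$-isocrystals. To allow other slopes we use *$F$-gauges* (§3). Modulo $p$, an $F$-gauge is a cycle of connections with Hodge and conjugate filtrations, linked by the Cartier transform. It is *stable* if its graded Higgs bundles are stable. The periodic Higgs–de Rham flows of Lan–Sheng–Zuo [LSZ19] give examples.

**Theorem 1.2.1** (Theorems 4.3.1 and 4.4.1). *Let $g\geq2$ and $p>p_0(g,n)$. Up to twist, there are finitely many stable $F$-gauges of rank $n$ on $X$ with coefficients in $\overline{\mathbb F}_p$. Each of them lifts to the ring of integers of a finite extension of $\mathbb Q_p$. The lift defines an absolutely irreducible $F$-isocrystal, and hence an everywhere unramified cuspidal automorphic representation.*

Mochizuki lifted ordinary nilpotent indigenous bundles to $F$-crystals [Moc96]. Ordinariness is a transversality condition that makes the lifting problem unobstructed. Theorem 1.2.1 needs no such condition, but it allows ramified coefficients. In particular, admissible nilpotent opers of any rank lift to $F$-isocrystals with generic slopes $0,1,\dots,n-1$ (Corollary 5.3.1).

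These results fall short of a full mod $p$ Langlands correspondence. The bound $p_0$ is not explicit, non-stable $F$-gauges are not lifted, and the lifting theorem is proved only for curves.

### 1.3. Heights of connections

As in [Del15], we regard Frobenius structures as fixed points in a moduli space. We have to exclude a curve $T$ of fixed points. Frobenius pullback multiplies the height of a family over $T$ by $p$, which settles the case $n=1$. In higher rank it can also destabilise some members of the family, and semistable reduction then lowers the height again.

Theorem 4.2.1 shows that this loss is at most a factor independent of $p$. We prove it by spreading out a residue computation in characteristic $0$ (Lemma 4.1.1). That computation is related to Simpson's question whether the connections with a given graded Higgs bundle form a closed set [Sim10]. It draws on the classical link between connections and the theta line bundle (see [Fal93]).

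### 1.4. The structure of the article

In §2 we recall the results we use. In §3 we define $F$-gauges. The height inequality is proved in §4.1 and §4.2, and Theorem 1.2.1 in §4.3 and §4.4. In §5 we deduce Theorems 1.1.2 and 1.1.1 and treat opers.

## 2. Notation

### 2.1. Curves

We put $k=\overline{\mathbb F}_p$. Until the end of §4 we assume $g\geq2$ and $p>n$.

For $i\in\mathbb Z/m$, let $X_i$ be the $i$-th Frobenius twist of $X=X_0$, and let $F:X_i\to X_{i+1}$ be the relative Frobenius. The composite $F^m$ of these maps is the $q$-Frobenius of $X$. We fix smooth projective lifts $\mathcal X_i$ over $W(\mathbb F_q)$.

The sheaf $\Omega$ and all connections are relative to the coefficient ring or parameter space. Stability always means geometric stability. A Higgs bundle $(E,\theta)$ of rank $n$ is *nilpotent* if $\theta^n=0$.

### 2.2. Moduli and heights

Fix an affine scheme $B$ of finite type over $\mathbb Z$ with a smooth surjection to the stack of curves of genus $g$. Let $\mathcal C/B$ be the resulting curve.

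Nilpotent Higgs bundles of rank $n$ are pure one-dimensional sheaves on the thickening $\theta^n=0$ of the zero section of the cotangent bundle. This thickening is projective over $B$. The construction of moduli of sheaves, [Sim94, §1] and [Lan04, Thm. 4.1], therefore gives a projective $B$-scheme $N$. Its geometric points are the S-equivalence classes of semistable nilpotent Higgs bundles of rank $n$ and degree $0$.

The same construction gives a very ample line bundle $\Theta$ on $N$. For a family $E$, the pullback of $\Theta$ is functorially a fixed positive power $\lambda(E)$ of
$$\det R\Gamma(E\otimes\Omega^{b})^{P(a)}\otimes\det R\Gamma(E\otimes\Omega^{a})^{-P(b)}.$$
Here $b\gg a\gg0$ are fixed and $P(a)=n(2a-1)(g-1)$. This formula defines $\lambda$ for any family of vector bundles, and $\lambda$ is multiplicative in exact sequences.

Let $Y$ and $T$ be smooth projective curves over an algebraically closed field, with $Y$ of genus $g$. Let $\mathcal E$ be a bundle on $Y\times T$ of rank $n$, with degree $0$ on the fibres over $T$. Riemann–Roch gives
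$$\deg\det R\Gamma(\mathcal E\otimes\Omega^a)=\mathrm{ch}_2(\mathcal E)+\tfrac{P(a)}n\deg(\mathcal E|_{y\times T}).$$
Hence there is an integer $c_0>0$, depending only on our choices, such that
$$\deg\lambda(\mathcal E)=-c_0\,\mathrm{ch}_2(\mathcal E).\tag{2.2.1}$$

Let $K$ be the function field of $T$. A semistable nilpotent Higgs bundle $E$ of rank $n$ and degree $0$ on $Y_K$ defines a morphism $\beta:T\to N$. Its *height* is $h(E)=\deg\beta^*\Theta$. The height is non-negative, and it vanishes exactly when $\beta$ is constant.

By Langton's theorem [HL10, Thm. 2.B.1], $E$ extends to a family $\mathcal E$ of semistable nilpotent Higgs bundles over $T$. Then $h(E)=\deg\lambda(\mathcal E)$.

### 2.3. Representations and isocrystals

Let $A$ be a finite local $\mathbb F_q$-algebra. By [Kat73, Prop. 4.1.1], representations $\pi_1(X)\to\mathrm{GL}_n(A)$ are equivalent to rank $n$ bundles $E$ on $X_A$ with an isomorphism $\varphi:F^{m*}E\to E$. At a closed point $x$, the geometric Frobenius and $\varphi^{\deg x}$ have the same characteristic polynomial.

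If $A$ is a field, $E$ is trivial on a finite étale cover. It is therefore semistable of degree $0$, and its degree $0$ subbundles over $k$ correspond to subrepresentations of $\pi_1(X_k)$. The same holds for its Frobenius pullbacks.

We use two further theorems.

- A representation of $\pi_1(U)$ over a finite extension of $\mathbb Q_p$ with finite local monodromy defines an overconvergent unit-root $F$-isocrystal [Cre87].
- An irreducible overconvergent $\overline{\mathbb Q}_p$-linear $F$-isocrystal of rank $n$ on $U$ is attached to a cuspidal automorphic representation of $\mathrm{GL}_n$ unramified on $U$, with matching Frobenius and Hecke eigenvalues [Abe18, Thm. 4.2.2]. The finite order condition on the determinant in that theorem is removed by a twist.

## 3. $F$-gauges

### 3.1. First definitions

We use an explicit form of the gauges of Fontaine–Jannsen [FJ21]; see also [Bha22]. Let $A$ be a $W(\mathbb F_q)$-algebra in which $p$ is nilpotent. For $p$-adically complete algebras we pass to the limit. Put
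$$A^\bullet=A[u,t]/(ut-p),\qquad \deg u=1,\quad\deg t=-1.$$

**Definition 3.1.1.** A *gauge* of rank $n$ on $\mathcal X_{i,A}$ is a graded $\mathcal O\otimes_AA^\bullet$-module $\mathcal G$ which locally has a basis of $n$ homogeneous elements with degrees in $[0,n-1]$. It is equipped with an $A^\bullet$-linear map $D:\mathcal G\to\mathcal G\otimes\Omega$ of degree $-1$ such that
$$D(fv)=tv\otimes df+fDv.$$
The multiset of degrees of a basis is the *type* of $\mathcal G$.

A gauge has three quotients:

- the connection $V(\mathcal G)=\mathcal G/(t-1)\cong\mathcal G^0$;
- the $p$-connection $E(\mathcal G)=\mathcal G/(u-1)\cong\mathcal G^{n-1}$;
- the graded Higgs bundle $H(\mathcal G)=\mathcal G/(u,t)$.

We write $[v]$ for the image of $v$ in $E(\mathcal G)$.

Suppose $pA=0$. Then $A^\bullet=A[t]\times_AA[u]$. By patching and the Rees construction, a gauge amounts to the following data:

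- a connection $(V,\nabla)$ with a decreasing filtration by subbundles such that $\nabla\,\mathrm{Fil}^j\subseteq\mathrm{Fil}^{j-1}\otimes\Omega$;
- a Higgs bundle $(E,\theta)$ with an increasing filtration by subbundles such that $\theta W_j\subseteq W_{j-1}\otimes\Omega$;
- an isomorphism of graded Higgs bundles $\mathrm{gr}\,V\cong\mathrm{gr}\,E$.

We call filtrations of either kind *transverse*.

**Construction 3.1.2.** To a gauge $\mathcal G$ on $\mathcal X_{i+1,A}$ we attach a connection $\Phi(\mathcal G)$ on $\mathcal X_{i,A}$, using the formulas of [Fal89, §II]. For a local lift $\phi$ of $F$, take $\phi^*E(\mathcal G)$ with the connection
$$\nabla(\phi^*[v])=\bigl(1\otimes\tfrac{d\phi}p\bigr)\phi^*[Dv].$$

Given two lifts $\phi_1,\phi_2$ and a local coordinate $x$, put $\zeta=(\phi_1^*x-\phi_2^*x)/p$ and write $D=D_x\,dx$. We glue by
$$\phi_1^*[v]\longmapsto\sum_{j\geq0}\zeta^j\,\phi_2^*\frac{[D_x^jv]}{j!},\qquad v\in\mathcal G^{n-1}.$$
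For $j\geq p$ we have $D_x^jv=t^{j-n+1}v_j$ for a unique $v_j\in\mathcal G^0$, and the fraction means $(p^{j-n+1}/j!)[v_j]$. Since $p>n$, these coefficients lie in $p\mathbb Z_p$. They tend to $0$ when $p>2$, which we assume.

If $A$ is $p$-torsion free, this is the Taylor isomorphism of $V(\mathcal G)[1/p]$. It is then horizontal, independent of $x$, and satisfies the cocycle condition, and
$$\Phi(\mathcal G)[1/p]=F^*V(\mathcal G)[1/p].\tag{3.1.1}$$
The gluing properties follow for every $A$, because a gauge on a curve lifts locally to a $p$-torsion free coefficient ring.

If $pA=0$, the gluing map is $\exp(\zeta\theta_x)$ and depends only on $E(\mathcal G)$. These formulas apply to any family $E$ of nilpotent Higgs bundles of rank $n$, and we denote the result by $C^{-1}(E)$.

By [LSZ15], this is the inverse Cartier transform of [OV07], up to the sign of $\theta$. Over $k$, it is an exact equivalence from Higgs sheaves with $\theta^n=0$ to connections whose $p$-curvature has vanishing $n$-th power. It preserves ranks and multiplies degrees by $p$, so it preserves semistability. Locally, the $p$-curvature of $C^{-1}(E)$ is $\pm F^*\theta$.

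**Definition 3.1.3.** An *$F$-gauge* on $X$ with coefficients in $A$ consists of gauges $\mathcal G_i$ on $\mathcal X_{i,A}$ and horizontal isomorphisms
$$\varphi_i:\Phi(\mathcal G_{i+1})\xrightarrow{\ \sim\ }V(\mathcal G_i),\qquad i\in\mathbb Z/m.$$
We write $V_i,E_i,H_i$ for the three quotients of $\mathcal G_i$. A *twist* multiplies $\varphi_0$ by a unit of $A$. If $A$ is a field of characteristic $p$, the $F$-gauge is *stable* if all the $H_i$ are stable.

Over such a field $\deg V_i=p\deg V_{i+1}$, so all these bundles have degree $0$.

**Example 3.1.4.** Let $K\supseteq\mathbb F_q$ be a field, and let $E$ be a bundle on $X_K$ with $F^{m*}E\cong E$. Its successive Frobenius pullbacks form an $F$-gauge, with canonical connections, zero Higgs fields and trivial filtrations. This $F$-gauge is stable exactly when all the pullbacks are stable bundles.

### 3.2. Basic properties

**Lemma 3.2.1.** *Over a field, suppose that a connection or a Higgs bundle of degree $0$ has a transverse filtration with stable graded Higgs bundle. Then it is stable, and such a filtration is unique up to shift.*

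*Proof.* A subobject inherits a filtration, whose graded is a Higgs subsheaf of the same rank and degree. This gives stability.

Given two such filtrations, shift the second as far as possible while keeping the identity a filtered map. The induced map on gradeds is a non-zero map between stable Higgs bundles of degree $0$. It is therefore an isomorphism, and the filtrations agree. ∎

**Lemma 3.2.2.** *A stable $F$-gauge is determined up to twist by the types of the $\mathcal G_i$ and the isomorphism classes of the Higgs bundles $E_i$.*

*Proof.* We have $V_i\cong C^{-1}(E_{i+1})$, and Lemma 3.2.1 determines the filtrations. The isomorphism $\mathrm{gr}\,V_i\cong\mathrm{gr}\,E_i$ is unique up to a scalar, which is absorbed by an automorphism of $V_i$. Each $\varphi_i$ is also unique up to a scalar. Automorphisms of the $\mathcal G_i$ absorb all but one of these. ∎

## 4. Main theorems

### 4.1. A residue computation

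**Lemma 4.1.1.** *Let $Y$ and $T$ be smooth projective curves over an algebraically closed field $\kappa$ of characteristic $0$, with $Y$ of genus $g$. Let $K=\kappa(T)$ and let $0\in T$ be a closed point.*

*Let $(V,\nabla,\mathrm{Fil})$ be a rank $n$ connection on $Y_K$ with a transverse filtration. Suppose that its graded Higgs bundle is identified with $(H,\theta)\otimes_\kappa K$, for some $(H,\theta)$ on $Y$. Suppose also that $(V,\nabla)$ extends to a bundle with connection $\mathcal V$ over $\mathcal O_{T,0}$.*

*Then, under the identification $\lambda(V)=\lambda(H)\otimes K$, a basis $\sigma$ of $\lambda(H)$ is a basis of $\lambda(\mathcal V)$.*

*Proof.* We extend $\mathcal V$ to $Y\times T$ and compute its second Chern character in two ways.

Cover $Y$ by two affine opens $Y_1,Y_2$, and split the filtration on each $Y_{a,K}$. The transition map is an automorphism
$$\gamma=1+\gamma_1+\gamma_2+\cdots$$
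of $H\otimes K$ on the intersection, where $\gamma_j$ raises the grading by $j$.

Put $T_1=T\smallsetminus\{0\}$. Choose an effective divisor $Z$ on $T_1$ such that the poles of each $\gamma_j$ on $T_1$ are bounded by $jZ$. Then $\gamma$ preserves $\bigoplus_jH^j\boxtimes\mathcal O(jZ)$, so it defines an extension of $V$ to $Y\times T_1$. Glue this to $\mathcal V$, spread out over a small affine neighbourhood $T_0$ of $0$. We obtain a bundle $\mathcal A$ on $Y\times T$.

On $T_1$, the divisor of the rational section $\sigma$ of $\lambda(\mathcal A)$ is $cZ$, for an integer $c$ depending only on the graded bundle $H$. By (2.2.1),
$$\mathrm{ord}_0(\sigma)+c\deg Z=-c_0\,\mathrm{ch}_2(\mathcal A).\tag{4.1.1}$$

We now compute $\mathrm{ch}_2(\mathcal A)$ from the Atiyah class. Since $T_1$ is affine, there is a rational form $\mu$ on $T$ such that $d+\mu$ is a connection on $\mathcal O(Z)|_{T_1}$. We choose connections on $\mathcal A$ in both directions, written as a $Y$-part plus a $T$-part.

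- On $Y_a\times T_0$, take $D_a=\nabla+\partial_a$, with $\partial_a$ arbitrary.
- On $Y_a\times T_1$, take $D'_a=\nabla'_a+\partial'_a$. In the $a$-th splitting, $\nabla'_a$ is a direct sum of connections on the $H^j|_{Y_a}$, and $\partial'_a$ is $d+j\mu$ on the $j$-th summand.

For this product cover, the class
$$\mathrm{ch}_2(\mathcal A)\in H^1(Y,\Omega_Y)\otimes H^1(T,\Omega_T)=\kappa$$
is represented, up to a universal sign, by the following $2$-form on the fourfold intersection:
$$\tfrac12\mathrm{tr}\bigl[(D_2-D_1)\wedge(D'_2-D_2)-(D'_1-D_1)\wedge(D'_2-D'_1)\bigr].$$
The pairing $\mathrm{tr}(\cdot\wedge\cdot)$ is alternating, so this form equals
$$\tfrac12\mathrm{tr}\bigl[(\nabla'_2-\nabla)\wedge(\partial'_1-\partial_2)+(\nabla'_1-\nabla)\wedge(\partial_1-\partial'_2)\bigr].$$

Forms regular on $Y_a\times(T_0\cap T_1)$ are coboundaries. We may therefore replace $\partial_a$ by $\partial'_a$ in this expression. For the induced filtration on endomorphisms we have
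$$\nabla-\nabla'_a\equiv\theta\pmod{\mathrm{Fil}^0},\qquad \partial'_1-\partial'_2\equiv d_T\gamma_1+\mu\gamma_1\pmod{\mathrm{Fil}^2}.$$
The trace vanishes on $\mathrm{Fil}^1$, so the form becomes $-\mathrm{tr}[\theta\wedge(d_T\gamma_1+\mu\gamma_1)]$.

Let $\xi\in K=H^1(Y_K,\Omega)$ be the class of $\mathrm{tr}(\theta\gamma_1)$. Because $\theta$ is constant along $T$,
$$\mathrm{ch}_2(\mathcal A)=\pm\mathrm{Res}_0(d\xi+\xi\mu)=\pm\mathrm{Res}_0(\xi\mu).$$
Together with (4.1.1), this gives
$$\mathrm{ord}_0(\sigma)=-c\deg Z\mp c_0\,\mathrm{Res}_0(\xi\mu).$$

We could equally have chosen $(2Z,2\mu)$ in place of $(Z,\mu)$. That doubles the right side and leaves the left side unchanged. Hence $\mathrm{ord}_0(\sigma)=0$. ∎

### 4.2. The height inequality

**Theorem 4.2.1.** *There are constants $M$ and $p_1$, depending only on $g$ and $n$, with the following property. Let $p>p_1$, and let $Y$ and $T$ be smooth projective curves over $k$, with $Y$ of genus $g$. Let $(\mathcal V,\nabla)$ be a family over $T$ of semistable connections of rank $n$ and degree $0$ on $Y$. If its generic member has a transverse filtration with stable graded Higgs bundle $H$, then*
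$$\deg\lambda(\mathcal V)\leq M\,h(H).$$

*Proof.* **Step 1: parameter spaces.** Consecutive Harder–Narasimhan slopes of the bundle underlying a semistable connection differ by at most $2g-2$. Otherwise the corresponding step of the filtration would be horizontal. Semistable connections of rank $n$ and degree $0$ on $\mathcal C/B$ therefore form a stack of finite type over $B$. Choose a smooth surjection onto it from an affine scheme $Q$, together with a trivialisation of $\lambda$ on $Q$.

Let $Q'\to Q$ parametrise the transverse filtrations whose graded Higgs bundle is stable with lowest index $0$. A stable graded Higgs bundle has no gaps in its grading, and the degrees of its pieces are bounded. Thus $Q'$ is of finite type.

Taking the graded defines $\beta:Q'\to N$. The multiplicativity of $\lambda$ gives an isomorphism $\tau:\lambda\to\beta^*\Theta$ on $Q'$. Through the trivialisation, we also view $\tau$ as a section of $\beta^*\Theta$.

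**Step 2: integrality in characteristic $0$.** Let $\eta\in N$ be a point whose residue field $L$ has characteristic $0$. Choose a section $f_0$ of $\Theta$ not vanishing at $\eta$. We claim that the function $w=\tau/f_0$ on the fibre $Q'_\eta$ is integral over $\mathcal O(Q\times_B\eta)$.

It suffices to check this on each reduced irreducible component of $Q'_\eta$. Let $L'$ be its function field, and let $A\subseteq L'$ be the image of $\mathcal O(Q\times_B\eta)$. Suppose that $w$ is not integral over $A$. Then $w^{-1}$ is not a unit of $A[w^{-1}]$. It therefore vanishes along a divisor on a normal model of $L'$ proper over $\mathrm{Spec}\,A[w^{-1}]$. This gives a divisorial valuation $v$ of $L'/L$ with $v(A)\geq0$ and $v(w)<0$.

Lift a transcendence basis of the residue field of $v$ over $L$. We get a subfield $L_1\supseteq L$ on which $v$ is trivial, and over which $L'$ has transcendence degree one. Over $\kappa=\overline{L_1}$, the valuation $v$ extends to the valuation at a point $0$ of a smooth projective curve $T'$.

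We now have a filtered connection on a constant curve over $\kappa(T')$. The connection extends over $0$, because $v(A)\geq 0$. Its graded Higgs bundle is stable and has constant moduli point, so it is constant. The grading is constant too, since a grading of a stable Higgs bundle is unique up to shift. Lemma 4.1.1 gives $v(w)=0$. This contradiction proves the claim.

**Step 3: spreading out.** Let $\overline S$ be the reduced closure of $\eta$ in $N$. A monic equation for $w$ spreads out over a dense open $S\subseteq\overline S$. We may take $S=\{f\neq0\}$, with $f\in H^0(\overline S,\Theta^b)$ divisible by $f_0$.

Clear denominators. For some $a$, the section $f^a\tau$ on $\beta^{-1}(S)$ then satisfies a monic equation whose $j$-th coefficient is a section of $\Theta^{j(ab+1)}$ on the whole of $Q\times_B\overline S$.

Repeat this for the components of the complement of $S$, discarding those that lie over a single prime. By noetherian induction, finitely many such sets $S$ cover the fibres of $N$ over all primes larger than some $p_1$. Let $M$ be the largest of the numbers $ab+1$ that occur.

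**Step 4: degrees.** Let $\mathcal V$ be as in the statement, and let $\beta:T\to N$ be the morphism defined by $H$. The generic point of $T$ maps into one of the sets $S$. Then $f^a\tau$ is a non-zero rational section of
$$\beta^*\Theta^{ab+1}\otimes\lambda(\mathcal V)^{-1}.$$

Over the completed local ring at a closed point of $T$, the family $\mathcal V$ lifts to $Q$ by smoothness. We obtain a point of $Q\times_B\overline S$ with values in that ring. The monic equation shows that $f^a\tau$ is regular there. The line bundle therefore has non-negative degree, which is the required inequality. ∎

**Lemma 4.2.2.** *Let $K=k(T)$. Let $E$ be a Higgs bundle of rank $n$ and degree $0$ on $Y_K$, with a transverse filtration whose graded $H$ is stable. Then $h(H)\leq h(E)$.*

*Proof.* The Rees construction gives a family over $\mathbb A^1_K$ with fibre $(E,c^{-1}\theta)$ at $c\neq0$ and fibre $H$ at $0$. By (2.2.1), the fibres at $c\in k^\times$ all have height $h(E)$.

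Resolve the resulting rational map $T\times\mathbb P^1\dashrightarrow N$. The pullback of $\Theta$ is nef and has degree $h(E)$ on every fibre over $\mathbb P^1$. The strict transform of $T\times\{0\}$ is a component of one of these fibres, and it has degree $h(H)$. ∎

### 4.3. Finiteness

From now on we assume $p>p_0(g,n):=\max(M,p_1,n,2)$.

**Theorem 4.3.1.** *Up to twist, there are finitely many stable $F$-gauges of rank $n$ on $X$ with coefficients in $k$. For a stable $F$-gauge over any field containing $k$, the Higgs bundles $E_i$ are defined over $k$.*

*Proof.* Stable $F$-gauges are parametrised by a $k$-scheme of finite type. Indeed, the bundles are bounded, and the filtrations and isomorphisms are parametrised by Quot and Isom schemes. Consider the morphism from this scheme to $N^m$ given by the $E_i$. By Lemma 3.2.2, it is enough to show that its image is finite.

Suppose it is not. Then there are a smooth projective curve $T$ and a stable $F$-gauge over $k(T)$ with $h(E_i)>0$ for some $i$.

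Extend each $E_i$ to a family $\mathcal E_i$ of semistable nilpotent Higgs bundles over $T$. Then $\mathcal V_i=C^{-1}(\mathcal E_{i+1})$ is a family of semistable connections extending $V_i$. Scaling the Higgs field to $0$ deforms the bundle $\mathcal V_i$ to $(F\times\mathrm{id})^*\mathcal E_{i+1}$. Since $F$ has degree $p$, formula (2.2.1) gives
$$\deg\lambda(\mathcal V_i)=p\,h(E_{i+1}).$$

Theorem 4.2.1 and Lemma 4.2.2 now yield
$$p\,h(E_{i+1})\leq M\,h(H_i)\leq M\,h(E_i).$$
Summing over $i\in\mathbb Z/m$ contradicts $p>M$. ∎

### 4.4. Lifting

Fix a stable $F$-gauge over a finite field $\mathbb F\supseteq\mathbb F_q$, and put $W=W(\mathbb F)$. Consider the functor of deformations of the gauges $(\mathcal G_i)$ to artinian local $W$-algebras for which $\Phi(\mathcal G_{i+1})$ and $V(\mathcal G_i)$ are isomorphic deformations of $V_i$, for all $i$.

**Theorem 4.4.1.** *This functor is pro-represented by a finite flat complete intersection $W$-algebra $R$. The $F$-gauge lifts to the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$. The lift defines an absolutely irreducible $F$-isocrystal on $X$, attached to an everywhere unramified cuspidal automorphic representation.*

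*Proof.* Put $d=n^2(2g-2)+2$.

**Deformations of the connections.** The connection $V_i$ is stable, so its deformation functor is pro-representable. By duality, the trace identifies $H^2_{\mathrm{dR}}(\mathcal End\,V_i)$ with $H^2_{\mathrm{dR}}(\mathcal O)=\mathbb F$.

The trace of an obstruction is the obstruction for the determinant. This vanishes, because the universal vector extension of the Jacobian is smooth. The deformation ring of $V_i$ is therefore a power series ring over $W$ in $\dim H^1_{\mathrm{dR}}(\mathcal End\,V_i)=d$ variables.

**Deformations of the gauges.** Let $\mathcal H^a$ be the sheaf of endomorphisms of degree $a$ of the graded module $\mathcal G_i$. A homogeneous basis and the operator $D$ both lift locally. Hence deformations of $\mathcal G_i$ are governed by the complex
$$\mathcal K=\bigl[\mathcal H^0\xrightarrow{[D,\,\cdot\,]}\mathcal H^{-1}\otimes\Omega\bigr].$$

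The $(u,t)$-adic filtration on $\mathcal H^a$ has associated graded $\mathcal End\,H_i$. So each $\mathcal H^a$ has rank $n^2$ and degree $0$, and $\chi(\mathcal K)=2-d$. By stability, the endomorphisms of $\mathcal G_i$ are scalars. Its deformation functor is thus pro-represented by a ring $R_i$, and
$$h^1(\mathcal K)-h^2(\mathcal K)=d-1.$$

The map $\mathbb H^2(\mathcal K)\to H^2_{\mathrm{dR}}(\mathcal End\,V_i)=\mathbb F$ is surjective. Indeed, $t\cdot\mathrm{id}\in\mathcal H^{-1}$ maps to the identity, whose trace is $n\neq0$. All obstructions lie in the kernel of this map, because $V_i$ is unobstructed.

It follows that $R_i$ has a presentation over $W$ with $h^1(\mathcal K)$ variables and $h^2(\mathcal K)-1$ relations. There are $d$ more variables than relations.

For each $i$, we have two maps from $\prod_j\mathrm{Spf}\,R_j$ to the deformation space of $V_i$, given by $\Phi(\mathcal G_{i+1})$ and $V(\mathcal G_i)$. Equating them imposes $d$ relations. Hence, for some $r$,
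$$R\cong W[[x_1,\dots,x_r]]/(f_1,\dots,f_r).\tag{4.4.1}$$

**The ring $R/p$ is artinian.** Otherwise there is a local homomorphism $R\to\mathbb F'[[z]]$, with $\mathbb F'$ finite, that does not kill the maximal ideal. By Grothendieck's existence theorem, it gives an $F$-gauge over $\mathbb F'[[z]]$. The generic fibre is stable, so by Theorem 4.3.1 the moduli point of each $E_i$ is constant.

The module of maps from the constant family to $E_i$ then has rank one. A generator is non-zero modulo $z$, hence an isomorphism by stability. So $E_i$ is constant, and so is $V_i\cong C^{-1}(E_{i+1})$.

The filtrations are constant on the generic fibre by Lemma 3.2.1, hence everywhere. The isomorphism between their gradeds is constant up to a unit. Each $\mathcal G_i$ is therefore a trivial deformation, which is a contradiction.

**Conclusion.** By (4.4.1), the elements $f_1,\dots,f_r,p$ form a regular sequence. So $R$ is a finite flat complete intersection over $W$, and it has a point with values in some $\mathcal O$.

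Modulo each power of the maximal ideal of $\mathcal O$, the lifts of $\varphi_i$ form a non-empty finite set. They can therefore be chosen compatibly, which gives an $F$-gauge over $\mathcal O$.

Let $\mathcal V_i$ be its connections. They are quasi-nilpotent, since the $V_i$ have nilpotent $p$-curvature. By (3.1.1) we have isomorphisms $F^*\mathcal V_{i+1}[1/p]\cong\mathcal V_i[1/p]$. Their composite makes $\mathcal V_0[1/p]$ an $F^m$-isocrystal with coefficients in $\mathcal O[1/p]$. It is overconvergent because $X$ is proper.

Suppose it has a non-zero proper subobject after a finite extension of coefficients. This is a horizontal subbundle of degree $0$. The reduction of its saturation contradicts the stability of $V_0$. So the $F$-isocrystal is absolutely irreducible, and Abe's theorem applies. ∎

## 5. Applications

In this section $g$ is arbitrary unless otherwise stated. We take the constants of §4 large enough to serve for all ranks at most $n$.

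### 5.1. De Jong's conjecture at $p$

**Theorem 5.1.1.** *There is a constant $p_0(g,s,e,n)$ such that, for $p>p_0$, every continuous $\rho:\pi_1(U)\to\mathrm{GL}_n(\mathbb F((z)))$ with inertia of exponent $e$ has finite image on $\pi_1(U_k)$.*

*Proof.* We may enlarge $\mathbb F_q$ and $\mathbb F$ freely.

We first reduce to the unramified case. Choose $\max(s,6)$ points of $X$ that include the points outside $U$. By Riemann–Roch, there is a function $f$ with simple zeros at these points and of degree bounded in terms of $g$ and $s$.

For $p>2e$, the cover $X'\to X$ given by $y^{2e}=f$ is geometrically connected. Its genus is at least $2$ and is bounded in terms of $g,s,e$. The pullback of $\rho$ is unramified on $X'$. We may therefore assume $U=X$ and $g\geq2$.

Choose a lattice stable under $\rho$. By §2.3 and Grothendieck's existence theorem, it gives a pair $(E,\varphi)$ over $\mathbb F[[z]]$. Extend scalars to an algebraic closure of $\mathbb F((z))$. By openness of semistability, $E$ and all its Frobenius pullbacks are semistable of degree $0$.

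The Jordan–Hölder length cannot decrease under pullback, and $F^{m*}E\cong E$. So the length is constant, and all Frobenius pullbacks of the stable factors of $E$ are stable.

After replacing $q$ by a power, $\varphi$ preserves an isotypic component $S\otimes\Lambda$ of the socle of $E$, where $S$ is stable and $\Lambda$ is a vector space. It acts there as the tensor product of an isomorphism $F^{m*}S\to S$ and an automorphism of $\Lambda$. An eigenvector gives a $\varphi$-stable copy of $S$. By induction, $(E,\varphi)$ is an iterated extension of pairs $(S_j,\psi_j)$ that define stable $F$-gauges, as in Example 3.1.4.

By Theorem 4.3.1, each $S_j$ is defined over $k$. Hence $\psi_j$ is a scalar $c_j$ times an isomorphism defined over $k$. The latter corresponds to a representation $\bar\rho_j$ with finite image.

Comparing Frobenius eigenvalues shows that each $c_j$ is a unit in a finite extension of $\mathbb F((z))$. By the theorems of Chebotarev and Brauer–Nesbitt,
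$$\rho^{\mathrm{ss}}\cong\bigoplus_j\bar\rho_j\otimes c_j^{\deg}.$$

An open subgroup of $\pi_1(X_k)$ therefore acts unipotently. Its image is topologically finitely generated, nilpotent and of finite exponent, so it is finite. ∎

**Corollary 5.1.2.** *Let $Y$ be a smooth projective geometrically connected variety over $\mathbb F_q$, of degree $\delta$ in some projective embedding. If $p>p_0(\delta,n)$, every continuous representation $\pi_1(Y)\to\mathrm{GL}_n(\mathbb F((z)))$ has finite image on $\pi_1(Y_k)$.*

*Proof.* After extending $\mathbb F_q$, take a smooth linear curve section. Its genus is bounded in terms of $\delta$, and its geometric fundamental group surjects onto $\pi_1(Y_k)$. ∎

### 5.2. Modularity

**Theorem 5.2.1.** *Let $p>p_0(g,s,e,n)$. Every irreducible continuous $\bar\rho:\pi_1(U)\to\mathrm{GL}_n(k)$ with inertia of exponent $e$ has a lift to $\mathrm{GL}_n(\overline{\mathbb Z}_p)$ with inertia of exponent $e$. The lift is attached to a cuspidal automorphic representation unramified on $U$. Up to twist, there are finitely many such $\bar\rho$.*

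*Proof.* By Clifford theory, $\bar\rho$ is induced from a geometrically irreducible representation over a constant extension of degree at most $n$. A lift of that representation induces a lift of $\bar\rho$. So we may assume that $\bar\rho$ is geometrically irreducible, with values in a finite field $\mathbb F$.

Let $\Pi$ be the quotient of $\pi_1(U)$ by the $e$-th powers of inertia elements, and let $\overline\Pi$ be its geometric part. These are fundamental groups of a root stack over $X$ whose stabilisers have order prime to $p$.

Let $\mathrm{ad}^0$ be the trace zero part of $\mathrm{End}(\bar\rho)$, and let $j:U\to X$ be the inclusion. Then $H^1(\overline\Pi,\mathrm{ad}^0)=H^1(X_k,j_*\mathrm{ad}^0)$ is finite. The group $H^2(\overline\Pi,\mathrm{ad}^0)$ embeds in $H^2(X_k,j_*\mathrm{ad}^0)$, which vanishes because $X_k$ has $p$-cohomological dimension at most $1$. Finally, $H^0(\overline\Pi,\mathrm{ad}^0)=0$, since $p>n$.

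By Hochschild–Serre, $H^1(\Pi,\mathrm{ad}^0)$ and $H^2(\Pi,\mathrm{ad}^0)$ are the kernel and cokernel of $\mathrm{Frob}-1$ on $H^1(\overline\Pi,\mathrm{ad}^0)$. They have the same dimension. So the deformation ring $R$ of $\bar\rho:\Pi\to\mathrm{GL}_n(\mathbb F)$ with Teichmüller determinant has a presentation of the form (4.4.1).

Let $\rho$ be a deformation to $\mathbb F'[[z]]$ with this determinant. By Theorem 5.1.1, its traces on $\overline\Pi$ are constant. By [Car94, Thm. 1], a deformation of an absolutely irreducible representation is determined by its traces, so $\rho|_{\overline\Pi}$ is the constant deformation. Schur's lemma gives $\rho=\bar\rho\otimes\chi$, with $\chi^n=1$ and $\chi\equiv1\bmod z$. Hence $\chi=1$.

It follows that $R/p$ is artinian, so $R$ is finite and flat over $W(\mathbb F)$. A point of $R$ in characteristic $0$ is an irreducible lift with finite local monodromy. It is automorphic by §2.3.

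For finiteness, restrict $\bar\rho$ to $\pi_1(X'_k)$, where $X'$ is the cover from the proof of Theorem 5.1.1. Let $\mathbb F_{q'}$ be a field of definition of $X'$. Each irreducible constituent extends to the fundamental group of $X'$ over the extension of $\mathbb F_{q'}$ of degree $n!$.

By Example 3.1.4 and Theorem 4.3.1, there are finitely many possible constituents. Frobenius reciprocity leaves finitely many possibilities for $\bar\rho|_{\overline\Pi}$. Each of them determines $\bar\rho$ up to twist. ∎

### 5.3. Opers

Let $g\geq2$. An *oper* is a connection of degree $0$ with a transverse filtration whose graded pieces $\mathrm{gr}^0,\dots,\mathrm{gr}^{n-1}$ are line bundles, and whose maps $\mathrm{gr}^j\to\mathrm{gr}^{j-1}\otimes\Omega$ are isomorphisms for $j\geq1$. Its graded Higgs bundle is stable. An oper is *admissible nilpotent* if its $p$-curvature is regular nilpotent at every point.

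**Corollary 5.3.1.** *Let $p>p_0(g,n)$. For each $i\in\mathbb Z/m$, let $V_i$ be an admissible nilpotent oper of rank $n$ on $X_{i,k}$. After tensoring with suitable connections of rank one, the $V_i$ are the reductions of the connections of an $F$-gauge in characteristic $0$. The associated $F$-isocrystal is absolutely irreducible. Its generic slopes, normalised by $v(q)=1$, are $0,1,\dots,n-1$.*

*Proof.* Write $V_i=C^{-1}(E_{i+1})$. The Higgs field of $E_i$ is everywhere regular nilpotent. For the filtration $W_j=\ker\theta^{j+1}$, we therefore have $\mathrm{gr}\,E_i\cong\mathrm{gr}\,V_i\otimes M_i$, with $M_i$ a line bundle of degree $0$.

The endomorphism $(L_i)\mapsto(F^*L_{i+1})$ of $\prod_i\mathrm{Pic}^0(X_{i,k})$ has eigenvalues of absolute value $\sqrt p$. Subtracting the identity gives an isogeny, so we can solve
$$F^*L_{i+1}\otimes L_i^{-1}\cong M_i.$$
Then the $E_i\otimes L_i$ and $V_i\otimes F^*L_{i+1}$ form a stable $F$-gauge. We rename them $E_i$ and $V_i$, and lift the $F$-gauge by Theorem 4.4.1.

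Let $v_0,\dots,v_{n-1}$ be a local homogeneous basis of the lifted gauge $\mathcal G_{i+1}$, with $\deg v_j=j$. The map $F^*\mathcal V_{i+1}\to\mathcal V_i$ sends $t^jv_j$ to $p^j\varphi_i([v_j])$. Its $r$-th exterior power is therefore divisible by $p^{r(r-1)/2}$. The quotient reduces to the composite
$$F^*{\textstyle\bigwedge^r}V_{i+1}\to F^*\det(V_{i+1}/\mathrm{Fil}^r)\cong\det C^{-1}(W_{r-1})\hookrightarrow{\textstyle\bigwedge^r}V_i.$$

The subbundle $C^{-1}(W_{r-1})\subseteq V_i$ is horizontal of rank $r$. Its graded is a Higgs subsheaf of $\mathrm{gr}\,V_i$, so generically it equals $\mathrm{gr}^0\oplus\dots\oplus\mathrm{gr}^{r-1}$. Hence $C^{-1}(W_{r-1})\to V_i/\mathrm{Fil}^r$ is generically an isomorphism.

All iterated composites of the reduced maps are therefore non-zero at the generic point. So the smallest generic slope of the $r$-th exterior power is $r(r-1)/2$. This holds for every $r$, which gives the stated slopes. ∎

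These $F$-isocrystals attain the Drinfeld–Kedlaya bound on the gaps between generic slopes [DK17]. Over the open set where their slopes are generic, the parabolicity theorem [DAd23] identifies the convergent monodromy group with the stabiliser of a full flag in the overconvergent one.
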